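\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pp}{\mathbf{P}^2}
\newcommand{\qq}{\mathbf{P}^1\times\mathbf{P}^1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title{A numerical classification of Bridgeland walls\\ on del Pezzo surfaces}
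\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the walls for moduli spaces of Bridgeland semistable objects on
every del Pezzo surface, for every Chern character and all divisorial stability
conditions. Stable objects exist exactly when a Dr\'ezet--Le Potier condition
and certain inequalities attached to full exceptional collections hold. We
deduce a numerical criterion for actual walls, and we decide which walls give
divisorial contractions, which give small contractions, and which leave the
moduli space unchanged. This extends results of Li and Zhao on the projective
plane.
\end{abstract}

\section*{Introduction}

Wall-crossing in the space of stability conditions produces birational models
of moduli spaces of sheaves on surfaces \cite{ABCH,BM1}. To use it, one has to
know where the walls are and what happens on each of them. Bayer and Macr\`i
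\cite{BM2} answered this for K3 surfaces. For $\pp$, Li and Zhao
\cite[Theorems 0.1, 0.4, 0.5]{LZ1} described the last wall, gave a numerical
criterion for actual walls, and located the divisorial wall for primitive
characters. In this paper we solve these three problems on an arbitrary complex
del Pezzo surface $X$. There is no restriction on the degree of $X$, or on the
rank or divisibility of the character.

\medskip
\textbf{Stability conditions on $X$.}
Put $H=-K_X$, and write $r=\ch_0$ and $d=H\cdot\ch_1$. A \emph{weight} is a
linear function on $\KK(X)$ of the form
\[
\theta=\ch_2^D-c\,r,\qquad D\in\Pic(X)_{\mathbb R},\quad c>0,
\]
where $\ch^D=\exp(-D)\,\ch$. With $\beta=H\cdot D$ and $d_\beta=d-\beta r$, it
defines a stability condition $\sigma_\theta$ with central charge
$-\theta+i\,d_\beta$. We call an object \emph{$\theta$-(semi)stable} if it is
$\sigma_\theta$-(semi)stable of phase $\frac12$, and we use the same words for
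its class. The stack of $\theta$-semistable objects of class $v$ is
$\cM_\theta(v)$, and $M_\theta(v)$ is its good moduli space. Every moduli space
for a divisorial stability condition, with any polarization and any phase in
$(0,1)$, has this form (Lemma \ref{lem:normal}). There are two questions.
\begin{enumerate}
\item Which classes are $\theta$-stable?
\item Where does $M_\theta(v)$ change as $\theta$ varies, and how?
\end{enumerate}

A class $\gamma$ is a \emph{Schur class} if $\gamma$ or $-\gamma$ is the class
of an $H$-slope stable torsion-free sheaf, or if $r(\gamma)=0$ and
$\ch_1(\gamma)$ is the class of an integral curve. Such a class has a
well-defined general object $F_\gamma$ (Corollary \ref{cor:schur}). We write
$\gamma\perp E$ if $\RHom(F_\gamma,E)=0$, and similarly $E\perp\gamma$ and
$\gamma\perp\gamma'$.

\begin{defn}\label{def:split}
A \emph{split decomposition} of $v$ is an expression $v=u+u'$, where $u,u'$ are
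positive integral multiples of Schur classes $\gamma,\gamma'$, such that:
\begin{enumerate}
\item[(i)] $\chi(u',u)<0$, $\chi(v,u)\le0$ and $\chi(u',v)\le0$;
\item[(ii)] for some full exceptional collection $(E_1,\dots,E_n)$ and some
$k$, we have $\gamma\perp E_i$ for $i\le k$ and $E_i\perp\gamma'$ for $i>k$.
\end{enumerate}
\end{defn}

These notions are numerical. Schur classes are described by Dr\'ezet--Le Potier
inequalities (Proposition \ref{prop:dlp}), and $\gamma\perp E$ is decided by
testing two mutations of $\gamma$ against the same inequalities (Proposition
\ref{prop:orth}). Here is the answer to the first question.

\begin{theorem}[Section \ref{sec:last}]\label{thm:A}
Let $\theta$ be a weight and let $v\in\KK(X)$ satisfy $\theta(v)=0$ and
$d_\beta(v)>0$. Then $v$ is $\theta$-stable if and only if $v$ is a Schur class
and $\theta(u)<0$ for every split decomposition $v=u+u'$ with
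$0<d_\beta(u)<d_\beta(v)$.
\end{theorem}

On $\pp$ we have $n=3$, so one of $\gamma,\gamma'$ is exceptional. This is why
the last wall in \cite{LZ1} comes from a single exceptional bundle. Already on
$\qq$ there are last walls whose lattice contains no exceptional class (Section
\ref{sec:ex}).

For the second question, let $\Lambda\subset\KK(X)$ be a saturated sublattice of
rank two containing $v$. The weights vanishing on $\Lambda$ form a
\emph{potential wall}. A point $\theta$ of it is \emph{generic} if its kernel in
$\KK(X)$ is exactly $\Lambda$. Let $\theta_\pm$ be weights close to $\theta$,
vanishing on $v$, and on opposite sides of the wall. If $\chi$ is not symmetric
on $\Lambda$, we label them so that $\chi(u,v)<\chi(v,u)$ whenever
$u\in\Lambda$ and $\theta_+(u)>0$. The wall is \emph{actual} at $\theta$ if
$\cM_{\theta_+}(v)\ne\cM_{\theta_-}(v)$. There are natural morphisms
$\pi_\pm:M_{\theta_\pm}(v)\to M_\theta(v)$.

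\begin{theorem}[Proposition \ref{prop:last}, Section \ref{sec:actual}]\label{thm:B}
Let $\theta$ be generic on a potential wall for $v$, and suppose that $v$ is
stable on at least one side. If $v$ is not $\theta$-stable, then
$\Lambda_{\mathbb Q}$ is spanned by the terms of a split decomposition of $v$,
and $M_{\theta_-}(v)$ is empty.

If $v$ is $\theta$-stable, then $\pi_\pm$ are birational morphisms of normal
irreducible spaces. The wall is actual if and only if $v$ is a sum of
$\theta$-stable classes which are not all proportional to $v$. For an actual
wall, consider the conditions:
\begin{enumerate}
\item[(a)] $\chi(E,v)=0$ for some $\theta$-stable exceptional object $E$;
\item[(b)] $v=u+u'$ for non-proportional $\theta$-stable classes with
$\chi(u,u')=-1$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item If neither (a) nor (b) holds, then $\pi_+$ and $\pi_-$ are small, and each
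contracts a curve.
\item If (a) or (b) holds and $\chi$ is not symmetric on $\Lambda$, then $\pi_+$
contracts a divisor and $\pi_-$ is an isomorphism.
\item If (a) or (b) holds and $\chi$ is symmetric on $\Lambda$, then $\pi_+$ and
$\pi_-$ are isomorphisms.
\end{enumerate}
\end{theorem}

By Theorem \ref{thm:A}, every condition in Theorem \ref{thm:B} is numerical.
Each can be checked in finitely many steps (Section \ref{sec:finite}). On $\pp$
the form $\chi$ is never symmetric on $\Lambda$, and (a) and (b) should be
compared with the two cases of \cite[Theorem 0.5]{LZ1}. We do not treat
non-divisorial stability conditions.

The main difficulty is to find the exceptional collection on a last wall.
Beyond such a wall, the general object has two Harder--Narasimhan factors, and
both may move in families. We show that the orthogonal of one factor has a
hereditary heart of finite length. Since the other factor moves in a
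\emph{complete} family, its Jordan--H\"older factors in this heart are constant,
and they form an exceptional collection. A second tool is a non-vanishing
statement in the K-theory of the moduli stack (Lemma \ref{lem:K}). It gives
irreducibility on the wall itself, and also the isomorphisms in Theorem
\ref{thm:B}.

\medskip
\textbf{Related work.}
The closest earlier work is \cite{LZ1}; the last wall on $\pp$ was first found
in \cite{CHW,Wo}. The form of Theorem \ref{thm:B} follows \cite{BM2}. On other
del Pezzo surfaces, Bridgeland stability of line bundles is studied in
\cite{AM1,MY}, projectivity in Picard rank two in \cite{AM2}, and smoothness in
\cite{LZ2}.

For sheaves, the existence theorem of \cite{DP} was extended to the
anticanonical polarization in degree at least three by Rudakov \cite{Ru} and
Levine--Zhang \cite{LeZ}. Proposition \ref{prop:dlp} is the version that we need
as an input. Coskun and Huizenga \cite{CH2} treated all polarizations on
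Hirzebruch surfaces. They found obstructions coming from an exceptional
collection cut into two pairs, and conjectured that these are the only new ones.
Definition \ref{def:split} and the example in Section \ref{sec:ex} are motivated
by their construction.

Several methods are borrowed. Restriction to an anticanonical curve is used as
in \cite{KO}. Lemma \ref{lem:K} is a stack version of Mukai's diagonal argument,
see \cite{ES,KLS}. The algorithm in Section \ref{sec:dlp} and the refinement in
Section \ref{sec:refine} adapt ideas of Derksen and Weyman \cite{DW1,DW2} for
quivers without relations.

\medskip
\textbf{Organization.}
Section \ref{sec1} fixes notation and lists the results we quote. Section
\ref{sec2} describes the moduli stacks and their general objects. Section
\ref{sec3} relates Schur classes to exceptional collections. The two theorems
are proved in Section \ref{sec4}. Section \ref{sec5} shows that the criteria are
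finite and gives examples.

\section{Stability conditions on $\Db(X)$}\label{sec1}

This section recalls the facts we use and reduces all divisorial stability
conditions to weights.

\subsection{Review and notations}

Write $K=K_X$ and $e=H^2$. A \emph{line} is a $(-1)$-curve. For a class of
non-zero rank put $\nu=\ch_1/r$, $\mu=d/r$ and $\Delta=\nu^2/2-\ch_2/r$. Slope
stability always refers to $\mu$. Riemann--Roch gives
\begin{gather}
\chi(a,b)=r(a)r(b)\Big(1-\frac e8+\frac{\xi^2}2-\Delta(a)-\Delta(b)\Big),
\qquad \xi=\nu(b)-\nu(a)+\frac H2,\label{eq:RR}\\
\langle a,b\rangle:=\chi(a,b)-\chi(b,a)=r(a)d(b)-r(b)d(a).\notag
\end{gather}
Thus $\chi(a,a)=r^2(1-2\Delta)$ if $r\neq0$, while $\chi(a,a)=-\ch_1^2$ in rank
zero. We put $W^\perp=\{G:\RHom(W,G)=0\}$ and define ${}^\perp W$ similarly. By
Serre duality, ${}^\perp W=W(H)^\perp$.

In an exceptional collection, $\RHom(E_j,E_i)=0$ for $j>i$. By \cite{KO}, every
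exceptional object is a shift of a slope stable bundle or of a line bundle on a
line, and every exceptional collection is part of a full one. After mutations,
the given collection may be placed at either end.

Deformations are taken in the algebraic stack of complexes without negative
self-extensions \cite{Li}, and ``general'' means very general. We use two
standard facts about an exact sequence $0\to A\to F\to B\to0$ in a heart.
\begin{itemize}
\item[(D1)] If $\Ext^1(A,B)=0$, the triangle extends to all small deformations
of $F$.
\item[(D2)] If $\Ext^{\ge2}(B,A)=0$, the stack of such extensions is a vector
bundle stack of rank $-\chi(B,A)$ over the stack of pairs $(A,B)$.
\end{itemize}

\subsection{Weights and potential walls}

Let $\Coh_\beta$ be the tilted heart. Its objects $G$ have $\HH^{-1}(G)$
torsion-free with Harder--Narasimhan (HN) slopes $\le\beta$, and $\HH^0(G)$ with
HN slopes $>\beta$. By Serre duality, $\Ext^{\ge3}$ vanishes between its
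objects.

For $D\in\Pic(X)_{\mathbb R}$ and $\omega$ ample, the \emph{divisorial}
stability condition $\sigma_{D,\omega}$ has central charge
$Z=-\ch_2^{D+i\omega}$. If $\omega=tH$ and $2c=\omega^2$, its heart is
$\Coh_\beta$, and rescaling $\operatorname{Im}Z$ gives $\sigma_\theta$. The
$\theta$-semistable objects form an abelian category $\cP_\theta$ of finite
length. For a divisorial $\sigma$, the notation $\cM_\sigma(v)$ always refers to
a phase in $(0,1)$. We quote the following results.

\begin{itemize}
\item[(S1)] \cite{AB,MS} The $\sigma_{D,\omega}$ vary continuously and have the
support property, so walls are locally finite. In particular, fix $\theta$ and a
bound on $d_\beta$. Only finitely many $\theta$-semistable classes satisfy the
bound. For $\sigma'$ close to $\sigma_\theta$, the $\sigma'$-semistable objects
of these classes lie in $\cP_\theta$, and the $\sigma'$-HN and Jordan--H\"older
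filtrations of $\theta$-semistable objects of these classes are filtrations in
$\cP_\theta$.
\item[(S2)] \cite{MS,Ma} Semistable objects for $\sigma_\theta$ satisfy
$d_\beta^2\ge2e\,r\,\ch_2^D$. For fixed $D$ and $c\gg0$, a given slope stable
sheaf with $\mu>\beta$ is $\sigma_\theta$-stable, and so is a given torsion-free
sheaf of rank one on an integral curve. The functor $F\mapsto F^\vee[1]$
exchanges the semistable objects of phase in $(0,1)$ for $D$ and for $-D$.
\item[(S3)] \cite{To,AHH} Semistability is open in families, and so is
membership in $\Coh_\beta$ for rational $\beta$. The stack $\cM_\sigma(v)$ is of
finite type and has a proper good moduli space. A family over an open curve
extends, after a finite cover, to a projective curve.
\item[(S4)] \cite{BM1} Let $\mathcal F$ be a family in $\cM_\theta(v)$ over a
smooth projective curve, and let $z$ be the class of its pushforward to $X$.
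Then $\theta(z)=0$ if and only if the curve maps to a point of $M_\theta(v)$.
\end{itemize}

\begin{lemma}\label{lem:normal}
The $\sigma_{D,\omega}$-semistable objects of phase in $(0,1)$ with
$-\operatorname{Re}Z/\operatorname{Im}Z=s$ form the category $\cP_\theta$, where
$\theta=\ch_2^{D+s\omega}-\frac12(1+s^2)\omega^2\,r$.
\end{lemma}
\begin{proof}
We have $\theta=-\operatorname{Re}Z-s\operatorname{Im}Z$. The triples
$(D,\omega,s)$ which give a fixed $\theta$ form a connected set, and it contains
a triple with $s=0$ and $\omega$ proportional to $H$. On this set, being stable
of the prescribed phase is an open condition. So is being strictly semistable of
that phase, because the stable factors stay stable and aligned. Semistability is
closed, so both conditions are constant.
\end{proof}

Statements about $\cP_\theta$ therefore apply to every $\cM_\sigma(v)$. By (S1),
in the situation of Theorem \ref{thm:B} the stack $\cM_{\theta_\pm}(v)$ is the
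open substack of $\cM_\theta(v)$ of objects all of whose subobjects in
$\cP_\theta$ have $\theta_\pm\le0$.

\section{The moduli stacks and their general objects}\label{sec2}

We show that a moduli stack which contains a stable object is smooth and
irreducible, even on a wall. We then identify its general object.

\subsection{The $\Ext^2$ vanishing property}

The next lemma is a variant of results in \cite{LZ1,LZ2}.

\begin{lemma}\label{lem:ext2}
For $A,B\in\cP_\theta$ we have $\Ext^i(A,B)=0$ unless $i=0,1$.
\end{lemma}
\begin{proof}
Put $\sigma_s=\sigma_{D+sH,tH}$, where $t^2e=2c$. The central charge of an
object $G$ is $p(s+it)$, where $p(z)=-\ch_2^{D+zH}(G)$. If $G$ is semistable for
some $s$, then $p$ has only real roots by (S2). Hence $\arg p(s+it)$ is
non-increasing in $s$, and strictly decreasing if $p$ is not constant.

By local finiteness of walls, the maximal phase $\phi^+_s(A)$ is continuous and
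is piecewise the phase of a semistable object. So it is non-increasing. It
strictly decreases near $s=0$, where the HN factors lie in $\cP_\theta$. Thus
$\phi_0^+(A(K))=\phi_1^+(A)<\frac12$, and Serre duality gives the claim.
\end{proof}

Hence $\cM_\theta(v)$ is smooth of dimension $-\chi(v,v)$, and its connected
components are irreducible.

\begin{lemma}\label{lem:dim}
\begin{enumerate}
\item The objects having a subobject of class $u$ in $\cP_\theta$ form a locus
of codimension at least $-\chi(u,v-u)$ in $\cM_\theta(v)$.
\item Suppose that $\chi(v,v)<0$, and that all Jordan--H\"older factors of the
general object of a component have classes proportional to $v$. Then this object
is stable.
\item If $v$ is $\theta$-stable and $\chi(v,v)<0$, then so is $mv$ for all
$m\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (D2) the stack of extensions has dimension $-\chi(v,v)+\chi(u,v-u)$, and its
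map to $\cM_\theta(v)$ is representable. This gives (1), and (2) follows. If $F$
is stable, then $F^{\oplus m}$ is semistable for all nearby stability
conditions. The same then holds for the general object of its component, so (2)
applies to it.
\end{proof}

\subsection{The irreducibility of the moduli stack}

Let $A_0$ be a $\sigma$-stable object of class $\gamma$, let $\cN$ be its
component in $\cM_\sigma(\gamma)$, and put $n=1-\chi(\gamma,\gamma)$. For
$G\in\Db(X)$ let $V(G)$ be the perfect complex on $\cN$ with fibre
$\RHom(A,G)[1]$ at $A$. This induces a linear map
$V:\KK(X)\to\KK_0(\cN)_{\mathbb Q}$ to the Grothendieck group of perfect
complexes. Derived exterior powers give the usual operations $\lambda^i$ on this
group.

\begin{lemma}\label{lem:K}
We have $\lambda^nV(\gamma)\ne0$ and $V(\gamma)\neq0$. Moreover, $mV(\gamma)$ is
not the class of a vector bundle if $m=1$, or if $m>0$ and $n\le1$.
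\end{lemma}
\begin{proof}
The complex $V(A_0)$ has rank $n-1$, so the case $n=0$ is clear. Let $n\geq1$.
Away from the point $A_0$, it is a vector bundle. Near $A_0$, the stack $\cN$ is
a $\mathbb G_m$-gerbe over a smooth $n$-fold, and $V(A_0)$ is locally a complex
$\OO\to\OO^n$. The derivative of this map is the Kodaira--Spencer isomorphism.
Hence $\bigwedge^nV(A_0)$ is locally a Koszul complex, and it is a line bundle
on the residual gerbe at $A_0$.

Since $\cN$ has a proper good moduli space, perfect complexes on it have finite
Euler characteristic. Choose $G$ with $\chi(\gamma,G)\ne0$. Then
$\bigwedge^nV(A_0)\otimes(V(G)^\vee)^{\otimes n}$ has $\mathbb G_m$-weight zero
and Euler characteristic $(-\chi(\gamma,G))^n\ne0$. So
$\lambda^nV(\gamma)\ne0$. The other claims follow, because $\lambda^n$ vanishes
on bundles of rank $n-1$.
\end{proof}

\begin{prop}\label{prop:irr}
If $\cM_\theta(v)$ contains a stable object $F$, then it is irreducible.
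\end{prop}
\begin{proof}
Let $\mathcal Y$ be any component. Choose a general $\sigma'$ close to
$\sigma_\theta$, so that classes of equal phase are proportional. Let $A'$, of
class $u$, be the first $\sigma'$-HN factor of the general object of
$\mathcal Y$, and let $B'$ be the quotient, possibly zero. Lemma \ref{lem:dim}
gives $\chi(u,v-u)\ge0$. As $\Hom(A',B')=0$, equality holds.

Take the general object in the component of $\cM_{\sigma'}(u)$ containing $A'$,
and let $A_0$ be a stable subobject of it of the same phase. Define $\gamma$,
$\cN$, $n$ from $A_0$ and $\sigma'$, and write $u=m\gamma$. By Lemma
\ref{lem:dim}(2), either $m=1$ or $n\le1$. For every $A\in\cN$ we have
$\Hom(A,B')=0$ and $\chi(A,B')=0$, so $\RHom(A,B')=0$. Therefore $V(F)$ has
class $mV(\gamma)$.

By Lemma \ref{lem:K}, $V(F)$ is not a vector bundle, so some $A\in\cN$ has a
non-zero map to $F$. This map is surjective in $\cP_\theta$, and
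$d_\beta(\gamma)\le d_\beta(u)\le d_\beta(v)$. Hence $\gamma=u=v$ and
$F\cong A\in\cN\subset\mathcal Y$.
\end{proof}

\subsection{The general stable object}

A \emph{brick} is an object $F$ with $\Hom(F,F)=\mathbb C$, $\Ext^i(F,F)=0$ for
$i\ne0,1$, and $(r,d)(F)\ne(0,0)$. A \emph{Schur object} is a brick isomorphic
to a complex of vector bundles in degrees $-1$ and $0$. A $\theta$-stable object
$F$ is a Schur object, by Lemma \ref{lem:ext2} and because $\Hom(\OO_x,F)=0$ for
all $x\in X$.

\begin{prop}\label{prop:brick}
Up to shift, a general deformation $F$ of a brick is one of the following:
\begin{enumerate}
\item a slope stable vector bundle;
\item $L\otimes I_{Z_1}\otimes I_{Z_2}^\vee$, with $L$ a line bundle and
$Z_1,Z_2$ disjoint reduced finite sets;
\item a torsion-free sheaf of rank one on an integral curve.
\end{enumerate}
Its derived restriction to a given smooth $C\in|H|$ is a shift of a semistable
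sheaf.
\end{prop}
\begin{proof}
\emph{Step 1: the restriction $G=F|_C$.} Consider the triangle
\[
\RHom(F,F)^*[-2]\to\RHom(F,F)\to\RHom_C(G,G).
\]
It shows that $\Ext^i_C(G,G)=0$ for $i\ne0,1$, and that the image of
$\Ext^1(F,F)$ in $\Ext_C^1(G,G)$ has codimension one. Since $\det F$ is rigid,
this image is the traceless part. So $G$ is general among complexes on $C$ with
its determinant.

Write $G=\bigoplus G_i$ as a sum of shifted indecomposable sheaves. A non-zero
extension between two summands would deform $G$ to an object with the same
determinant and fewer endomorphisms. Hence $\Ext^1(G_i,G_j)=0$ for $i\ne j$, and
$\RHom(G_i,G_j)=0$ by Serre duality. So all $G_i$ have the same slope. By
\cite{At}, an indecomposable sheaf deforms with fixed determinant to a sum of
distinct stable sheaves. Thus the $G_i$ are shifts of distinct stable sheaves,
and their determinants are general subject to having a fixed product. In
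particular:
\begin{itemize}
\item[$(*)$] no proper non-zero summand of $G$ has determinant in the countable
group $\Pic(X)|_C$.
\end{itemize}

\emph{Step 2: the structure of $F$ in codimension one.} Step 1 holds for
countably many curves at once. So we may choose $C$ such that all $\HH^i(F)$ are
locally free at its generic point.

Suppose that the $G_i$ have finite slope. Then $\HH^i(F)\otimes\OO_C$ embeds in
the bundle $\HH^i(G)$, so $\HH^i(F)$ is locally free along $C$ and restricts to
$\HH^i(G)$. By $(*)$, after a shift, $G$ is a sheaf. As $C$ is ample, $\HH^i(F)$
has finite support for $i\ne0$. The bundle $U=\HH^0(F)^{**}$ restricts to $G$,
so it is slope semistable. A saturated subsheaf of the same slope would restrict
to a summand of $G$. So $U$ is slope stable by $(*)$.

Otherwise the $G_i$ are shifted skyscraper sheaves at distinct points. Near each
of these points, $F$ is a shift of the structure sheaf of a curve transverse to
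$C$. Each one-dimensional component of the support of $F$ cuts out a summand of
$G$. By $(*)$ there is just one such component.

\emph{Step 3: the remaining points.} The sheaves $\sExt^q(F,F)$ have finite
support for $q\ge2$, and $\sExt^1(F,F)$ is torsion. The local-to-global spectral
sequence then gives $\sExt^q(F,F)=0$ for $q\ge2$. So the minimal free complex of
$F$ at any point lies in two consecutive degrees. In rank zero it is a
generically invertible square matrix, and we are in case (3).

In non-zero rank, $\HH^2(\sExt^0(F,F))=\Ext^2(U,U)=0$. So $\Ext^1(F,F)$ surjects
onto $\HH^0(\sExt^1(F,F))$, and the constant terms of the local matrices can be
deformed freely. For general $F$ these matrices therefore degenerate
transversally, in codimension $|r|+1$. This gives (1) if $|r|\ge2$ and (2) if
$|r|=1$.
\end{proof}

\begin{cor}\label{cor:schur}
The classes of Schur objects are the Schur classes. The Schur objects of class
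$\gamma$ form an irreducible stack. If $d_\beta(\gamma)>0$, its general member
$F_\gamma$ lies in $\Coh_\beta$ and is $\sigma_\theta$-stable for fixed $D$ and
$c\gg0$.
\end{cor}
\begin{proof}
By the proposition, a general deformation of a Schur object is a slope stable
torsion-free sheaf $F$, or $F^\vee[1]$ for such an $F$, or a sheaf as in (3). By
(S2) all such objects are stable for suitable $D$ and $c\gg0$, so they are Schur
objects. Any two of the same class lie in one stack $\cM_\sigma(\gamma)$, which
is irreducible by Proposition \ref{prop:irr}.
\end{proof}

A Schur class has $\chi(\gamma,\gamma)\le1$, and we call it \emph{exceptional}
if equality holds. By semicontinuity, an orthogonality relation between Schur
classes holds as soon as it holds for some Schur objects of these classes.

\section{Schur classes and exceptional collections}\label{sec3}

Section \ref{sec:ext} constructs Schur objects as extensions. Sections
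\ref{sec:dlp} and \ref{sec:orth} make Definition \ref{def:split} numerical.
Section \ref{sec:refine} produces exceptional collections from orthogonal
families.

\subsection{Schur objects by extensions}\label{sec:ext}

\begin{lemma}\label{lem:two}
Let $\gamma\perp\gamma'$ be Schur classes with $d_\beta>0$, and suppose that
$h=-\chi(\gamma',\gamma)>0$. Let $A$ and $B$ be sums of $a>0$ and $a'>0$ general
Schur objects of classes $\gamma$ and $\gamma'$. Let $0\to A\to F\to B\to0$ be a
general extension, of class $v$.

Then $F$ is a direct sum of fewer than $a+a'$ Schur objects, each an iterated
extension of summands of $A$ and $B$. These have either a single class, or two
linearly independent classes $\delta\perp\delta'$. They have a single class if
$\chi(v,v)\le1$, $\chi(v,\gamma)\le0$ and $\chi(\gamma',v)\le0$.
\end{lemma}
\begin{proof}
Let $A_i$ and $B_j$ be the summands. Since $\RHom(B_j,A_i(K))=0$, we have
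$\RHom(B_j,A_i)=\RHom_C(B_j|_C,A_i|_C)$. The two restrictions are shifted
semistable sheaves of different slopes, so this complex lies in a single degree.
That degree is odd and lies in $[0,2]$. Hence $\RHom(B_j,A_i)=\mathbb C^h[-1]$.
Endomorphisms of $F$ are thus pairs of endomorphisms of $A$ and $B$ compatible
with the extension class. Note also that distinct general objects of one
non-exceptional class have only $\Ext^1$ between them, by Corollary
\ref{cor:schur} and Lemma \ref{lem:ext2}.

If neither class is exceptional, then $F$ is simple, as all components of the
extension class are non-zero.

Suppose that only $\gamma=[E]$ is exceptional. The extension class is a general
map $\bigoplus_j\mathbb C^h\to\mathbb C^a$. If $a<a'h$, an endomorphism of $F$
gives a matrix of size $a$ with $a+1$ eigenvectors in general position. So $F$
is simple. If $a\ge a'h$, then $F=E^{\oplus(a-a'h)}\oplus\bigoplus_jR_j$, where
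$R_j$ is the universal extension of $B_j$ by $E$. It is a mutation of $B_j$,
hence a brick in ${}^\perp E$. Since $\chi(v,\gamma)=a-a'h$, the claims follow.
The case where only $\gamma'$ is exceptional is symmetric.

If both are exceptional, $F$ is a general representation of the Kronecker quiver
with $h$ arrows. By \cite{Ka} it is a sum of bricks of one dimension vector if
$\chi(v,v)\le1$. Otherwise it is a sum of copies of the members of an
exceptional pair.
\end{proof}

\subsection{The Dr\'ezet--Le Potier inequalities}\label{sec:dlp}

\begin{prop}\label{prop:dlp}
A class $v$ of rank $r>0$ is a Schur class if and only if $\chi(v,v)\le1$, the
class is primitive in case $\chi(v,v)=0$, and $\chi(E,v)\le0$ for every
exceptional bundle $E$ with $r(E)<r$ and $0\le\mu(E)-\mu(v)\le e$.
\end{prop}

The classes of integral curves are the lines, the fibres of conic bundles, and
the nef and big classes. So the proposition describes all Schur classes. It also
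shows that a Schur class with $\chi(\gamma,\gamma)\ge0$ is primitive.

\begin{lemma}\label{lem:lattice}
Let $\xi\in\Pic(X)_{\mathbb Q}$. There are $\xi_0\in\xi+\Pic(X)$ and a
contraction $\pi:X\to Y$ of disjoint lines $\ell_i$, with $Y=\pp$ or $\qq$, such
that $|H\xi_0|\le e/2$ and $|\ell_i\xi_0|\le1/2$ for all $i$.
\end{lemma}
\begin{proof}
For any $\pi$, adding multiples of the $\ell_i$ achieves the second condition.
We can then change the degree by any multiple of $3$ if $Y=\pp$, or of $2$ if
$Y=\qq$. This settles the case $e\ge2$.

Let $e=1$. We may assume that $|H\xi|\le1/2$ and that $\xi^2$ is maximal among
translates of the same degree. Then $|\alpha\xi|\le1$ for every root $\alpha$.
For a line $\ell$, let $n(\ell)$ be an integer nearest to $\ell\xi$, taken to be
$0$ if $|\ell\xi|\le1/2$. It suffices to find a contraction to $\qq$ with
$\sum n(\ell_i)$ even. Suppose that all these sums are odd.

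Contracting one component in each singular fibre of a conic bundle gives $\qq$
or $\mathbf F_1$, and changing one choice exchanges the two. Hence
$n(\ell)+n(\ell')$ has the same parity for all singular fibres $\ell+\ell'$ of a
given conic bundle. Take a contraction of lines $l_1,\dots,l_8$ to $\pp$, and
let $l_{ij}$ be the strict transform of the line through two of the points.
Choose $Q\in\Pic(X)$ with $Q\ell\equiv n(\ell)\pmod2$ on the basis
$l_1,\dots,l_8,l_{12}$. The relations $l_{ij}+l_j=l_{ik}+l_k$ extend the
congruence to all $l_{ij}$. It then holds on the corresponding basis after a
permutation or a quadratic transformation. These generate the Weyl group, so it
holds for all lines.

For a contraction to $\qq$ we have $H\equiv\sum\ell_i\pmod 2$, so $QH$ is odd.
Three of the numbers $Ql_i$ have the same parity. If $\alpha$ is the difference
of two of these three lines, then $H\pm\alpha$ are lines on which $n$ is odd. So
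$|H\xi\pm\alpha\xi|>1/2$ for both signs, and $|\alpha\xi|>1/2$. But three real
numbers cannot have all their distances in $(1/2,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dlp}]
Rank one is clear, so let $r\ge2$. We first prove sufficiency.

\emph{Step 1: a Gaeta-type resolution} (compare \cite{CH1}). Apply Lemma
\ref{lem:lattice} to $\nu(v)+H/2$, and twist $v$ so that $\xi_0=\nu(v)+H/2$.
Then
\[
v=\pi^*v_Y+\sum m_i[\OO_{\ell_i}(-1)],\qquad 0\le m_i\le r.
\]
By hypothesis $\chi(v_Y\otimes L)\le0$ for all line bundles $L$ of degree zero
on $Y$. Choose $L$ of least positive degree with $\chi(v_Y\otimes L)>0$. Expand
$v_Y\otimes L$ in the basis
\[
\OO,\ \OO(-1),\ \OO(-2)\qquad\text{or}\qquad
\OO,\ \OO(-1,0),\ \OO(0,-1),\ \OO(-1,-1).
\]
On $\pp$ the first coefficient is positive and the last is non-positive. On
$\qq$ the first three are non-negative. So the positive coefficients precede the
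negative ones.

Twist these line bundles back by $L^{-1}$ and pull them back to $X$. Shift those
with negative coefficient by $[1]$, append the $\OO_{\ell_i}(-1)$, and omit
terms with coefficient zero. We obtain
\begin{equation}\label{eq:seq}
v=a_1\gamma_1+\dots+a_m\gamma_m,\qquad a_i>0,\qquad
\gamma_i\perp\gamma_j\ \text{ for } i<j,
\end{equation}
with linearly independent Schur classes, all having $d_\beta>0$ for one $\beta$.

Let $\mathcal C$ be the extension closure of these exceptional objects. They
have no $\Ext^{\ge2}$ between them. By (D1) and (D2), the objects of
$\mathcal C$ of a given class form an irreducible open substack. Let $N$ denote
the pullback of the hyperplane class of $\pp$, or of either ruling of $\qq$. A
general map from the negative to the positive part of $v_Y$ is injective with
locally free cokernel $F_Y$, by Bertini's theorem. Its restriction to a curve of
class $N$ is again a general map, so $F_Y$ is balanced on that curve. A general
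extension of $\bigoplus\OO_{\ell_i}(-1)^{\oplus m_i}$ by $\pi^*F_Y$ is locally
free, as $m_i\le r$. So the general $F\in\mathcal C$ of class $v$ is a bundle
which is balanced on general curves of class $N$.

\emph{Step 2: reduction.} If $\chi(\gamma_{i+1},\gamma_i)<0$ for some $i$,
replace these two terms by the summands given by Lemma \ref{lem:two}. This
preserves the properties of \eqref{eq:seq} and the condition
$F_{\gamma_i}\in\mathcal C$, and it lowers $\sum a_i$. So we may assume that
$\langle\gamma_{i+1},\gamma_i\rangle\ge0$ for all $i$.

By (D1), the general $F$ has a subobject of class $a_1\gamma_1$ and a quotient
of class $a_m\gamma_m$ in $\Coh_\beta$. Since $F$ is a bundle, $r(\gamma_1)>0$.
Hence all $\gamma_i$ have positive rank and their slopes are non-increasing. The
subobject and the quotient are then a subsheaf and a torsion-free quotient
sheaf. If $m=1$, the hypotheses and Lemma \ref{lem:dim}(3) show that $v$ is a
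Schur class.

\emph{Step 3: the case $m\ge2$ does not occur.} Put $\nu_i=\nu(\gamma_i)$, and
let $\xi$ be one of
\[
\nu_m-\nu_1+H/2,\qquad \nu(v)-\nu_1+H/2,\qquad \nu_m-\nu(v)+H/2.
\]
Then $H\xi\le e/2$, and $N\xi\ge0$ because $F$ is balanced. By the Hodge index
theorem, $\xi^2>0$ implies $H\xi>0$. Moreover $\xi^2\le e/4$, with equality only
for $\xi=H/2$.

Now $\chi(\gamma_1,\gamma_m)=0$ and \eqref{eq:RR} give
$\Delta(\gamma_1)+\Delta(\gamma_m)\le1$, with equality only if $\nu_1=\nu_m$.
Non-exceptional Schur classes have $\Delta\ge1/2$, and $\gamma_1,\gamma_m$ are
independent. So one of them is exceptional. Accordingly let $E$ be
$F_{\gamma_1}$ or $F_{\gamma_m}(H)$. It has rank $s<r$, and $\chi(E,v)>0$. This
number is given by \eqref{eq:RR} with the second or third $\xi$ above. By
hypothesis $H\xi<-e/2$, so $\xi^2\le0$. If $s\ge2$, we get the contradiction
\[
\chi(E,v)\le-\frac{rs}8+\frac r{2s}+\frac s{2r}<1.
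\]

So $E$ is a line bundle, and $\xi\equiv\pm\xi_0$ modulo $\Pic(X)$. Move the
coefficients of the $\ell_i$ in $\xi$ towards those of $\pm\xi_0$, one unit at a
time. No step decreases $\xi^2$, and each changes $H\xi$ by one. Stop if $H\xi$
enters $[-e/2,e/2]$. If it never does, add copies of $N$ until the degree is
that of $\pm\xi_0$; again $\xi^2$ does not decrease. The result corresponds to a
line bundle $E'$ with $0\le\mu(E')-\mu(v)\le e$ and $\chi(E',v)\ge\chi(E,v)>0$.
This contradicts the hypothesis.

\emph{Necessity.} The inequalities follow from slope stability and Serre
duality. Suppose that $v=kv_0$ is a Schur class with $\chi(v,v)=0$, $v_0$
primitive and $k>1$. Then $v_0$ is a Schur class by what we have proved. A sum
of $k$ general objects of class $v_0$ has no extensions between its summands, so
it has no stable deformation. This contradicts Proposition \ref{prop:irr} for
$c\gg0$.
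\end{proof}

\subsection{Orthogonality to an exceptional sheaf}\label{sec:orth}

Since $E\perp\gamma$ means $\gamma\perp E(K)$, it is enough to treat one side.

\begin{prop}\label{prop:orth}
Let $\gamma$ be a Schur class and $E$ an exceptional sheaf with
$\chi(\gamma,E)=0$. If $E$ is torsion, then $\gamma\perp E$. If $E$ is a bundle,
then $\gamma\perp E$ if and only if both of the following hold.
\begin{enumerate}
\item Up to sign, $\gamma-\chi(E,\gamma)[E]$ and
$\gamma-\chi(\gamma,E(H))[E(H)]$ are Schur classes.
\item If $\gamma$ is non-exceptional of rank $1$, then $\mu(E)<\mu(\gamma)$. If
it is non-exceptional of rank $-1$, then $\mu(E)\ge\mu(\gamma)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E$ be supported on a line $\ell$. In rank zero, the support of $F_\gamma$
is disjoint from $\ell$. In rank $\pm1$, $F_\gamma$ is a shifted line bundle
near $\ell$. In higher rank it is a shift of a stable bundle $U$, and
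$\Ext^2(U,U(-\ell))=\Hom(U,U(K+\ell))^*=0$. Indeed $H(K+\ell)\le0$, and the two
bundles have different determinants. So $U|_\ell$ is general, hence balanced. In
each case $\chi(\gamma,E)=0$ gives $\gamma\perp E$.

Let $E$ be a bundle. Mutations give equivalences
${}^\perp E(-H)\simeq{}^\perp E\simeq{}^\perp E(H)$. They act invertibly on
$(r,d)$, so they preserve bricks, and they send $\gamma$ to the two classes in
(1). By Proposition \ref{prop:brick}, (1) is necessary.

Conversely, assume (1). We claim that ${}^\perp E$ contains a brick of class
$\pm\gamma$. Put $y=\mu(\gamma)-\mu(E)$ and $s=r(E)$. If $y<0$, the first
mutated class has slope $\mu(E)+y/(1-s^2y)$. If $r(\gamma)=0$, it has slope
$\mu(E)-1/s^2$. If $y>e$, the second has slope
$\mu(E(H))+(y-e)/(1+s^2(y-e))$. So, after replacing $(\gamma,E)$ by a mutated
pair, we may assume that $0\le y\le e$.

Let $F$ be a slope stable sheaf of class $\pm\gamma$. A non-zero map $E(H)\to F$
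would be an isomorphism, contrary to $\chi(F,E)=0$. So $\Ext^2(F,E)=0$. A
non-zero map $F\to E$ is injective of some finite colength $k$, and
$0=\chi(F,E)=1-ks$. Then $F=I_x\otimes E$, and we use the brick
$I_x^\vee\otimes E\in{}^\perp E$. If there is no such map, then
$F\in{}^\perp E$. This proves the claim.

Return to the original pair, and deform the brick generically. Unless $\gamma$
is non-exceptional of rank $\pm1$, it becomes a shift of $F_\gamma$. In the
remaining case it is a shift of $L\otimes I_{Z_1}\otimes I_{Z_2}^\vee$. Put
$G=E\otimes L^{-1}$. Orthogonality gives $\HH^0(X,G)\cong G|_{Z_2}$ and
$\HH^2(X,G)\cong G|_{Z_1}$. So $Z_2\ne\emptyset$ forces $\mu(G)\ge0$, and
$Z_1\ne\emptyset$ forces $\mu(G)\le-e$. Hence this brick is a shift of a Schur
object of class $\gamma$ exactly when (2) holds.
\end{proof}

\subsection{Exceptional collections from orthogonal families}\label{sec:refine}

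\begin{lemma}\label{lem:heart}
Let $W$ be the general object of a non-exceptional Schur class of positive rank.
Put $b_1=\mu(W)$ and $b_0=b_1-e$. For every rational $b$ outside a discrete
subset of $(b_0,b_1)$, the category $\cH=W^\perp\cap\Coh_b$ is the heart of a
bounded t-structure on $W^\perp$, and $d_b>0$ on its non-zero objects. It has
finite length, and $\Ext_X^{\ge2}$ vanishes between its objects.
\end{lemma}
\begin{proof}
For $b\in[b_0,b_1)$, both $W$ and $W(K)[1]$ lie in $\Coh_b$. So $\Ext^i(W,-)$
vanishes on $\Coh_b$ for $i\ne0,1$, and the t-structure restricts to $W^\perp$.
Subobjects of objects of $\cH$ have $\Hom(W,-)=0$, and quotients have
$\Ext^1(W,-)=0$.

Put $\vartheta=\chi(W,-)$. It is positive on points, and
\begin{equation}\label{eq:neg}
\vartheta(G)\le0\quad\text{for slope semistable $G$ with } b_0<\mu(G)\le b_1.
\end{equation}
To see this, we may take $G$ stable and locally free. Then $\Ext^2(W,G)=0$, and
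$\Hom(W,G)=0$ unless $G=W^{**}$. In that case either $G=W$, or $W=I_Z\otimes G$
with $G$ a line bundle and $Z\neq\emptyset$. Both give $\vartheta(G)\le0$.

Let $G$ be slope stable with $\vartheta(G)=0$ and with slope in a compact subset
of $(b_0,b_1)$. Then \eqref{eq:RR} and the Hodge index theorem give
$\Delta(G)\le\frac12-\epsilon$ for a uniform $\epsilon>0$. Since
$\chi(G,G)\le1$, the rank of $G$ is bounded. So the slopes of such sheaves are
discrete; choose $b$ different from them. Then $\vartheta>0$ on all non-zero
objects of $\Coh_b$ with $d_b=0$. Hence $d_b>0$ on $\cH$, and $\cH$ has finite
length because $b$ is rational.

It remains to prove that $\Hom(S',S(K))=0$ for simple objects $S,S'$ of $\cH$.

\emph{Case 1: $S\notin\Coh_{b_1}$.} The last HN factor $G$ of $\HH^0(S)$ has
slope in $(b,b_1]$ and is a quotient of $S$. So $\Ext^1(W,G)=0$, and
\eqref{eq:neg} gives $G\in\cH$. Thus $S=G$. As $\mu(G(K))<b$, we get
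$\Hom(S',G(K))=0$.

\emph{Case 2: $S'\notin\Coh_{b_0}$.} The first HN factor $G$ of $\HH^{-1}(S')$
has slope in $(b_0,b]$, and $G[1]\subset S'$. In the same way $S'=G[1]$. Then
$\Hom(S',S(K))=\Hom(G,\HH^{-1}(S)(K))=0$ by slopes.

\emph{Case 3: $S'$ and $S(K)$ lie in $\Coh_{b_0}$.} Let $I$ be the image of a
map $S'\to S(K)$ in this heart. As a quotient of $S'$, it has
$\vartheta(I)\ge0$. Put $J=I(H)$, a subobject of $S$ in $\Coh_{b_1}$.

Let $G\subset\HH^{-1}(S/J)$ be the HN piece of slope $b_1$, possibly zero, and
let $J'\subset S$ be the preimage of $G[1]$. Then
$\Ext^{-1}(W,S/J')=\Hom(W,\HH^{-1}(S/J'))=0$, so $\Hom(W,J')=0$. The other even
groups $\Ext^i(W,J')$ vanish, because $W[1]$ and $W(K)[1]$ lie in $\Coh_{b_1}$.
With \eqref{eq:neg} we obtain $\vartheta(J)\le\vartheta(J')\le0$.

Riemann--Roch gives $\vartheta(J)-\vartheta(I)=r(W)\,d_{b_0}(I)\ge0$. Hence
$d_{b_0}(I)=\vartheta(I)=0$. The sheaf $\HH^{-1}(I)\subset\HH^{-1}(S)(K)$ has
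slopes less than $b_0$, so it vanishes. Thus $I$ has finite support, and
$\vartheta(I)=0$ forces $I=0$.
\end{proof}

\begin{prop}\label{prop:refine}
Let $W$ be the general object of a non-exceptional Schur class of non-zero rank.
Suppose that $\cM_\sigma(\delta)$ contains a stable object and that all its
objects lie in $W^\perp$. Then $F_\delta$ lies in the triangulated subcategory
generated by an exceptional collection contained in $W^\perp$. The same holds
for ${}^\perp W$.
\end{prop}
\begin{proof}
By derived duality and ${}^\perp W=W(H)^\perp$, it suffices to treat $W^\perp$
with $r(W)>0$. Take $\cH$ as in Lemma \ref{lem:heart}. A shift of $F_\delta$
lies in $\cH$. Indeed, by Proposition \ref{prop:brick}, it would otherwise have
a non-zero cohomology object $\OO_Z$, and $\OO_Z\notin W^\perp$.

By (S3), two general objects of $\cM_\sigma(\delta)$ are members $G_t,G_{t'}$ of
a family over a smooth projective curve $T$. The associated integral functor
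maps $\Db(T)$ to $W^\perp$. The class $[\OO_t]-[\OO_{t'}]$ is infinitely
divisible in $\KK_0(T)$, whereas $\KK_0(W^\perp)=\KK_0(\cH)$ is free abelian on
the simple objects. So $G_t$ and $G_{t'}$ have the same Jordan--H\"older factors
in $\cH$.

It now suffices to prove the following by induction on the length. If
$G\in\cH$ and all its small deformations have the same factors, then the
distinct factors can be ordered to form an exceptional collection.

Replace $G$ by a general deformation, and let $S\subset G$ be simple. Since
$\dim\Hom(S,-)$ is constant near $G$, the inclusion extends to all first order
deformations. So $\Ext^1(G,G)\to\Ext^1(S,G)$ is zero. It is also surjective,
because $\Ext^2(G/S,G)=0$. Hence $\Ext^1(S,G)=0$.

By (D2), deformations of $G/S$ lift to deformations of $G$, so induction applies
to $G/S$. If $S$ is a factor of $G/S$, we are done. Otherwise
\[
1\le\chi(S,G)=1-\sum_{S'}\dim\Ext^1(S,S'),
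\]
where $S'$ runs over all factors of $G$. So $S$ is exceptional, and it can be
appended to the collection for $G/S$.
\end{proof}

\section{The last walls and the criterion for actual walls}\label{sec4}

We prove Theorem \ref{thm:A} in Section \ref{sec:last} and complete the proof of
Theorem \ref{thm:B} in Section \ref{sec:actual}.

\subsection{The last walls}\label{sec:last}

\begin{prop}\label{prop:last}
Let $\theta$ be generic on a potential wall for $v$. Suppose that $v$ is not
$\theta$-stable but is stable on one side, which we call $\theta_+$. Then
$\cM_{\theta_-}(v)$ is empty, and there is a split decomposition $v=u+u'$ into
$\theta$-semistable classes with $\theta_+(u)<0$.
\end{prop}

Since $\langle u,v\rangle=-\chi(u',u)>0$, this labelling of the sides agrees
with the one in the introduction.

\begin{proof}
An object stable for both $\theta_+$ and $\theta_-$ is $\theta$-stable. So, by
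Corollary \ref{cor:schur}, $v$ is not $\theta_-$-stable. If $\chi(v,v)<0$, then
$\cM_{\theta_-}(v)$ is empty by Lemma \ref{lem:dim}(2). Otherwise $v$ is
primitive, and the same conclusion holds.

The object $F=F_v$ lies in $\cP_\theta$. Let $u_1,\dots,u_k\in\Lambda$ be the
classes of its HN factors for $\sigma'=\sigma_{\theta_-}$, so that $k\ge2$. For
$i<j$ we have $\chi(u_i,u_j)\le0$. Lemma \ref{lem:dim}(1), applied to each step
of the filtration, shows that all these numbers vanish.

Each $u_i$ is a positive integral multiple of a $\sigma'$-stable class
$\gamma_i$. If $\chi(u_i,u_i)<0$, take $\gamma_i=u_i$, by Lemma
\ref{lem:dim}(2). Otherwise take the class of a stable factor, which is
primitive. Comparing phases and using Lemma \ref{lem:ext2}, we get
\begin{equation}\label{eq:all}
\RHom(A,B)=0\quad\text{for all } A\in\cM_{\sigma'}(\gamma_i),\
B\in\cM_{\sigma'}(\gamma_j),\ i<j.
\end{equation}
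If $k\ge3$, then $\gamma_2$ and $\gamma_3$ span $\Lambda_{\mathbb Q}$. On
$\cN=\cM_{\sigma'}(\gamma_1)$ this gives $V(\gamma_1)=0$, contrary to Lemma
\ref{lem:K}. So $k=2$. Put $u=u_1$ and $u'=u_2$, and let $0\to A\to F\to B\to0$
be the HN filtration.

Since $F$ is simple, the extension does not split, and $\Hom(B,A)$, $\Hom(F,A)$
and $\Hom(B,F)$ vanish. This gives condition (i) of Definition \ref{def:split}.

If $\gamma_1$ or $\gamma_2$ is exceptional, we obtain (ii) by completing it to a
full exceptional collection, with $\gamma_1$ last or $\gamma_2$ first. Suppose
that neither is exceptional. One of them has non-zero rank, as
$\langle\gamma_1,\gamma_2\rangle\ne0$. If it is $\gamma_1$, then \eqref{eq:all}
and Proposition \ref{prop:refine} give an exceptional collection in
$F_{\gamma_1}^\perp$ which generates a subcategory containing $F_{\gamma_2}$. We
complete it on the right. If it is $\gamma_2$, we use ${}^\perp F_{\gamma_2}$
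and complete on the left. In both cases (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $v$ be $\theta$-stable. Then $v$ is a Schur class and $F_v$ is
$\theta$-stable. Let $v=u+u'$ be a split decomposition with
$d_\beta(u),d_\beta(u')>0$. Condition (ii) places $F_\gamma$ in
$\langle E_{k+1},\dots,E_n\rangle$ and $F_{\gamma'}$ in
$\langle E_1,\dots,E_k\rangle$. So $\gamma\perp\gamma'$.

By condition (i), the extension $F$ of Lemma \ref{lem:two} is a sum of Schur
objects of a single class. It therefore deforms into $\cM_\sigma(v)$, where
$\sigma$ has the same $D$ and $c\gg0$. By Proposition \ref{prop:irr} it deforms
to $F_v$. By (D1), $F_v$ has a subobject of class $u$ in $\Coh_\beta$. Hence
$\theta(u)<0$.

Conversely, let $v$ be a Schur class which is not $\theta$-stable. The weights
$\theta'$ with the given value of $\beta$ form an open convex subset
$\Omega_\beta$ of an affine space. For a class $u$, consider the affine function
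\[
f_u(\theta')=\theta'(u)\,d_\beta(v)-\theta'(v)\,d_\beta(u).
\]
Its sign compares the phases of $u$ and $v$. The function $f_u$ determines $u$
modulo $\mathbb Rv$, because $\Omega_\beta$ and $d_\beta$ span the dual of
$\KK(X)_{\mathbb R}$.

Let $U\subset\Omega_\beta$ be the open set of $\theta'$ for which there is a
$\sigma_{\theta'}$-stable object of class $v$. It is non-empty by Corollary
\ref{cor:schur}. It is also convex: at any two of its points a single general
Schur object is stable, and the heart is fixed.

Join a point of $U$ to $\theta$, and let $\theta^*$ be the point where the
segment leaves $U$. By (S1), near $\theta^*$ the set $U$ is a polyhedral cone
bounded by hyperplanes $f_u=0$. At a general point of one of its facets, the
classes aligned with $v$ form a lattice of rank two. Lemma \ref{lem:normal} and
Proposition \ref{prop:last} give a split decomposition with
$d_\beta(u),d_\beta(u')>0$ such that $f_u$ vanishes on this facet and is
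negative on $U$. Then $f_u(\theta^*)=0$, so $f_u(\theta)\ge0$. This means that
$\theta(u)\ge0$.
\end{proof}

\subsection{The criterion for actual walls}\label{sec:actual}

In this section $\theta$ is generic on a potential wall with lattice $\Lambda$,
and $v$ is $\theta$-stable. Write $\cM_0,\cM_\pm$ for the three moduli stacks
and $M_0,M_\pm$ for their good moduli spaces. These spaces are normal and
irreducible by Lemma \ref{lem:ext2} and Proposition \ref{prop:irr}. The
morphisms $\pi_\pm$ are proper and birational, hence surjective.

A non-exceptional $\theta$-stable class $x$ has infinitely many stable objects.
A general one has no non-zero maps to or from a given object of $\cP_\theta$.
Hence
\begin{equation}\label{eq:nef}
\chi(x,y)\le0\quad\text{and}\quad\chi(y,x)\le0\qquad
\text{for all $\theta$-semistable } y.
\end{equation}

\begin{lemma}\label{lem:negative}
If $v=u+u'$ with $u$ and $u'$ $\theta$-semistable, then $\chi(u,u')\le-1$.
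\end{lemma}
\begin{proof}
The irreducible space $M_0$ has at least two points, so $v$ is not exceptional.
If $u$ is proportional to $v$, then $v$ is not primitive, so $\chi(v,v)<0$ and
the claim follows.

Otherwise, take semistable objects of classes $u$ and $u'$. Let $S_1,S_2$ be
stable factors of them which span the two edges of the cone generated by all
their factors. Write $v=x_1+x_2$ with $x_i\in\mathbb Q_{>0}[S_i]$. Then
$u=sx_1+tx_2$ with $s\ne t$ in $[0,1]$. Put
\[
m=\min\{-\chi(x_1,x_2),-\chi(x_2,x_1)\}\ge0.
\]
By \eqref{eq:nef} for $v$, we have $\chi(x_i,x_i)\le m$. Therefore
\[
\chi(u,u')\le m\big(s(1-s)+t(1-t)-s(1-t)-t(1-s)\big)=-m(s-t)^2.
\]

Suppose that $m=0$, say $\Ext^1(S_1,S_2)=0$. Some multiple $kv$ is the class of
a sum of copies of $S_1$ and $S_2$, and by (D1) this sum has no stable
deformation. If $\chi(v,v)<0$, this contradicts Lemma \ref{lem:dim}(3) and
Proposition \ref{prop:irr}. If $\chi(v,v)=0$, then all $\chi(x_i,x_j)$ vanish,
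so $\chi$ vanishes on $\Lambda$. Then $\Lambda$ contains a non-zero class $z$
with $r(z)=d(z)=0$. As $\theta(z)=0$, we have $\ch_1(z)\ne0$. So $\chi(z,z)>0$
by the Hodge index theorem, a contradiction.
\end{proof}

Let $\mathcal Z\subset\cM_0$ be the locus of objects with a Jordan--H\"older
factor not proportional to $v$. It is the complement of $\cM_+\cap\cM_-$. It is
the preimage of a closed subset of $M_0$, and $\pi_\pm$ are isomorphisms away
from this subset.

\begin{lemma}\label{lem:divisor}
If $\mathcal Z$ contains a divisor, then (a) or (b) of Theorem \ref{thm:B}
holds.
\end{lemma}
\begin{proof}
Let $F$ be general in the divisor, let $A\subset F$ be a stable subobject of
class $u$, and let $B=F/A$ have class $u'$. Lemmas \ref{lem:dim}(1) and
\ref{lem:negative} give $\chi(u,u')=-1$. If $u$ is exceptional, then
$\chi(u,v)=0$, which is (a). Assume that it is not. If $B$ is stable, we have
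(b).

Otherwise write $u'=y_1+y_2$, where $y_1$ is the class of a proper non-zero
subobject of $B$. The stack of extensions has the same dimension as the divisor,
so $B$ is general in a component of $\cM_\theta(u')$. Hence
$\chi(y_1,y_2)\ge0$. On the other hand, $\chi(u+y_1,y_2)\le-1$ by Lemma
\ref{lem:negative}, and $\chi(u,y_i)\le0$ by \eqref{eq:nef}. It follows that
\[
\chi(u,y_2)=-1,\qquad\chi(u,y_1)=\chi(y_1,y_2)=0.
\]
Apply Lemma \ref{lem:negative} to $y_1$ and $v-y_1$, in both orders. We get
$\chi(y_1,u)<0$ and $\chi(y_2,y_1)<0$, so
$\langle y_1,u\rangle<0<\langle y_1,y_2\rangle$. Thus $y_1=su+ty_2$ with
$s,t>0$. But then $\chi(u,y_1)=s\chi(u,u)-t<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:iso}
Suppose that (a) holds with $u=[E]$, or that (b) holds. Choose the sign
$\varepsilon$ such that $\theta_\varepsilon(u)>0$. Then $\pi_\varepsilon$ is an
isomorphism.
\end{lemma}
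\begin{proof}
By Zariski's main theorem, it suffices to show that no curve is contracted. A
contracted curve gives a family $\mathcal F$ in $\cM_\varepsilon$ over a smooth
projective curve $T$. Since $X$ has a full exceptional collection, we can write
\[
[\mathcal F]=v\boxtimes[\OO_T]+\sum z_j\boxtimes\eta_j,\qquad
\eta_j=[\OO_T(t_j)]-[\OO_T],
\]
with $z_j\in\KK(X)$ and $t_j\in T$. Put $z=\sum z_j$. By (S4), all weights on
the wall near $\theta$ vanish on $z$, while $\theta_\varepsilon(z)\ne0$. So $v$
and $z$ span $\Lambda_{\mathbb Q}$.

In case (a), every member of the family has $\Hom(E,-)=0$, and hence lies in
$E^\perp$. So $\chi(E,z)=\chi(E,v)=0$. This contradicts $\chi(E,E)=1$.

In case (b), put $\cN=\cM_{\sigma_{\theta_\varepsilon}}(u)$ and
$n=1-\chi(u,u)=-\chi(u,v)$. Objects of $\cN$ have no non-zero maps to members of
the family, or to a $\theta$-stable object of class $u'$. So $V(u')$ is the
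class of a line bundle $L$, and $V(v)$ is the class of a bundle of rank $n$.
Likewise $V(v)+\sum V(z_j)\eta_j$ is the class of a bundle of rank $n$ on
$\cN\times T$.

Write $\lambda_t=\sum\lambda^it^i$, and define the linear map
\[
\rho(x)=\text{the coefficient of $t^n$ in }\ 
\lambda_t(V(v))\cdot\frac{d}{dt}\log\lambda_t(V(x)).
\]
As $\eta_i\eta_j=0$, we have
$\lambda_t(y\eta_j)=1+\eta_j\,t\frac d{dt}\log\lambda_t(y)$ for
$y\in\KK_0(\cN)$. So the vanishing of $\lambda^{n+1}$ on the two bundles of rank
$n$ gives $\rho(v)=0$ and $\sum\rho(z_j)\eta_j=0$. Pushing forward to $\cN$, we
get $\rho(z)=0$. Thus $\rho$ vanishes on $\Lambda$. However,
$\lambda_t(V(v))=\lambda_t(V(u))(1+tL)$ gives $\rho(u')=L\cdot\lambda^nV(u)$,
which is non-zero by Lemma \ref{lem:K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:last}, we may assume that $v$ is $\theta$-stable. The
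locus $\mathcal Z$ is non-empty exactly when $v$ is a sum of $\theta$-stable
classes not all proportional to $v$. If it is empty, then $\cM_+=\cM_-$. If not,
it meets both $\cM_+$ and $\cM_-$, because $\pi_\pm$ are surjective. Then each
side has a semistable object which is unstable on the other side, and the wall
is actual. We assume this from now on.

Choose $G\in\Db(X)$ such that $\chi(G,-)$ vanishes on $v$ but not on $\Lambda$.
Let $\mathcal L$ be the line bundle $\det\RHom(G,-)$ on $\cM_0$. The
automorphism group of a polystable object $\bigoplus S_i^{\oplus m_i}$ acts on
$\mathcal L$ through $\prod\det^{\chi(G,S_i)}$. By \cite[Theorem 10.3]{Al},
$\mathcal L$ descends to line bundles $\mathcal L_\pm$ on $M_\pm$, but it does
not descend to $M_0$. Since $\cM_0$ is smooth, we obtain:
\begin{itemize}
\item[$(\dagger)$] if $\cM_0\setminus\cM_\pm$ has codimension at least two, then
$\mathcal L_\pm$ is not pulled back from $M_0$.
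\end{itemize}

Suppose that neither (a) nor (b) holds. Then $\mathcal Z$ has codimension at
least two, by Lemma \ref{lem:divisor}. A divisor in the normal space $M_\pm$ is
generically Cartier, so its preimage in $\cM_\pm$ contains a divisor. Hence
$\pi_\pm$ are small. By $(\dagger)$ they are not isomorphisms, so they contract
curves. This is case (1).

Suppose that (a) or (b) holds, and let $u$ be as in Lemma \ref{lem:iso}. Then
$\langle u,v\rangle\ge0$, by \eqref{eq:nef} in case (a) and by Lemma
\ref{lem:negative} in case (b). If $\chi$ is not symmetric on $\Lambda$, this
gives $\theta_-(u)>0$, so $\pi_-$ is an isomorphism. If $x$ is the class of a
subobject with $\theta_+(x)>0$, then
\[
\chi(x,v-x)<\chi(v-x,x)\le-1.
\]
So $\cM_0\setminus\cM_+$ has codimension at least two. If $\pi_+$ contracted no
divisor, then $\mathcal L_+$ would be the pullback of $\mathcal L_-$ from
$M_-\cong M_0$. This contradicts $(\dagger)$, and proves (2).

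Finally, let $\chi$ be symmetric on $\Lambda$. In case (b), apply Lemma
\ref{lem:iso} to both $u$ and $u'$. In case (a) we also have $\chi(v,E)=0$, and
the proof of that lemma applies on the other side with ${}^\perp E$ in place of
$E^\perp$. This proves (3).
\end{proof}

\section{Applications: finiteness and examples}\label{sec5}

\subsection{The criteria are finite}\label{sec:finite}

\begin{prop}
For given $v$ and $\theta$, the conditions of Theorems \ref{thm:A} and
\ref{thm:B} can be checked by finitely many computations in $\KK(X)$.
\end{prop}
\begin{proof}
In Proposition \ref{prop:dlp}, a bundle $E$ with $\chi(E,v)>0$ has bounded rank
and slope, and \eqref{eq:RR} bounds $\nu(E)$. So Schur classes are recognized by
induction on the rank. Proposition \ref{prop:orth} then recognizes the relations
$\gamma\perp E$, and in particular exceptional collections.

Let $x$ be a multiple of a Schur class with $r(x)\ne0$, $r(x)\theta(x)\ge0$ and
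$0<d_\beta(x)\le d_\beta(v)$. Bogomolov's inequality gives
\[
\ch_1^D(x)^2\ge2r(x)\theta(x)+2c\,r(x)^2.
\]
By the Hodge index theorem there are finitely many such $x$. In a split
decomposition violating Theorem \ref{thm:A}, either $r(u)>0$ or $r(u')<0$,
because $\langle u,u'\rangle>0$. So one of its terms is in this finite set. The
same bound covers the $\theta$-stable summands of non-zero rank in Theorem
\ref{thm:B}. Those of rank zero are determined by an effective $\ch_1$ of
bounded degree. On an actual wall, an object $E$ as in (a) is one of these
summands, since $\chi(E,-)$ is positive on some summand.

It remains to bound the exceptional collections, and only those constructed in
Proposition \ref{prop:last} are needed. If $\gamma$ or $\gamma'$ is exceptional,
condition (ii) is just $\gamma\perp\gamma'$. Otherwise the collection comes from
Proposition \ref{prop:refine}. In the notation of its proof, its members satisfy
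\[
\chi(S,S)=1,\qquad\chi(W,S)=0,\qquad0<d_b(S)\le|d_b(\delta)|.
\]
By \eqref{eq:RR} and the Hodge index theorem, $\chi(x,x)$ is positive definite
on the common kernel of $\chi(W,-)$ and $d_b$. So there are finitely many
candidates for $S$. Any completion of the collection can be used in (ii), and
one is found by enumeration.
\end{proof}

\subsection{Two concrete examples}\label{sec:ex}

We first give a last wall of a kind that does not occur on $\pp$. On $X=\qq$,
take the full exceptional collection
\[
\OO(-1,-3),\quad\OO,\quad\OO(0,1),\quad\OO(1,-2)
\]
used in \cite{CH2}. Put
\[
u=[\OO(0,1)]+[\OO(1,-2)],\qquad u'=[\OO]-[\OO(-1,-3)].
\]
Then $v=u+u'$ has Chern character $(2,(2,2),-5)$, and
\[
\chi(u,u)=-2,\qquad\chi(u',u')=-6,\qquad\chi(u,u')=0,\qquad\chi(u',u)=-16.
\]
The potential wall is given by $D=(x,-3-3x)$ and $2c=1-2x-6x^2$. On it,
\[
\theta(\OO(1,-2))=3x+\tfrac12,\qquad\theta(\OO)=-2x-\tfrac12.
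\]

Line bundles on $X$ are stable for all divisorial stability conditions
\cite{AM1}. Let $x$ be slightly less than $-1/6$. Then a non-split extension of
$\OO(0,1)$ by $\OO(1,-2)$ is $\theta$-stable. The structure sheaf of a smooth
curve of type $(1,3)$ is stable just above the value of $c$ at which
$\theta(\OO)=0$, and also for $c\gg0$. By convexity it is $\theta$-stable.

So non-split extensions of these two objects are $\theta_+$-stable, and $v=u+u'$
is a split decomposition. By Theorem \ref{thm:A}, this is a last wall. The form
$\chi(y,y)$ is even on $\Lambda=\mathbb Zu\oplus\mathbb Zu'$, so $\Lambda$
contains no exceptional class. Since $u'$ has rank zero, this wall is not seen
by slope stability for any polarization.

Case (3) of Theorem \ref{thm:B} also occurs. Let $\ell+\ell'$ be a singular
fibre of a conic bundle, and let $v$ be the class of the structure sheaf of a
fibre. Then $v=[\OO_\ell(-1)]+[\OO_{\ell'}]$. Choose $D$ such that $\theta$
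vanishes on both summands, and take $c\gg0$. By (S2) all three classes are
$\theta$-stable. Condition (b) holds, and $\chi$ is symmetric on $\Lambda$.
Crossing this wall changes the sheaf on the singular fibre and leaves the moduli
space unchanged.

\end{document}
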